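\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hyp}{\mathbb H^3}
\newcommand{\Sn}{\mathbb S}
\newcommand{\Mt}{\widetilde M}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Isom}{Isom}
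\newcommand{\framed}[1]{\par\medskip\noindent\fbox{\begin{minipage}{0.96\linewidth}#1\end{minipage}}\par\medskip}

\title[Anosov flows in dimension four]{A hyperbolization theorem for Anosov flows in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an Anosov flow without product strips on a closed $4$-manifold is orbit equivalent, up to time reversal, to a flow built from a group invariant Peano curve by the construction of Fenley, Mann and Potrie. In particular, the manifold is finitely covered by a circle bundle over a closed hyperbolic $3$-manifold. Nothing is assumed about the fundamental group, the Lyapunov exponents or the regularity of the foliations. As an application, all Anosov flows on four dimensional circle bundles are of this form. The main step is a uniform bound on the conformal capacities of annuli in stable leaves.
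\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction.}

A hyperbolic flow carries information on the topology of its phase space. For Axiom A flows with strong transversality, Meddane \cite{meddane} showed that the whole De Rham cohomology is computed by a finite dimensional complex of dynamical currents. The two basic examples of such flows behave in opposite ways. Morse-Smale gradient flows exist on every closed manifold. Anosov flows are expected to exist on very few, and knowing that they recover the cohomology does not tell us which ones. That question goes back to Smale \cite{smale}. We address it in dimension four.

In this dimension one of the invariant bundles is a line. After reversing time if necessary, we always assume that $\dim E_u=1$ and $\dim E_s=2$. For half a century the only known examples were suspensions of automorphisms of $\mathbb T^3$, and Verjovsky's conjecture asserted that there are no others. It was disproved in 2026 by Fenley, Mann and Potrie \cite{FMP}, with the following construction. Let $\Gamma\subset\Isom(\Hyp)$ be a cocompact lattice which also acts on the circle, and let
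$$f:\Sn^1\longrightarrow \Sn^2=\partial\Hyp$$
be continuous and equivariant. Such a map is a Peano curve, and the first ones were found by Cannon and Thurston \cite{CT}. Suppose that the diagonal action on $\Sn^1\times\Hyp$ is free. On the quotient, consider the flow which moves $(\theta,p)$ by pushing $p$ along the geodesic towards $f(\theta)$. We call it a \emph{Cannon-Thurston flow}. The lattices in \cite{FMP} are torsion free; we allow torsion. Many of these flows are orbit equivalent to smooth Anosov flows \cite{FMP}.

One may wonder whether these examples are the first members of a flexible family, as happened in dimension three. We show that they are forced by a simple topological property. The orbit space of the flow lifted to the universal cover is homeomorphic to $\R^3$. It is foliated by stable \emph{planes} and by unstable \emph{lines}, and every point cuts its line into a positive and a negative ray. We say that a nondegenerate arc in a plane \emph{spans a product strip} if the positive rays issued from its points all meet the same planes, or if the negative rays do. In a suspension every arc spans a product strip. In dimension three the corresponding objects are the product regions, and they occur only in suspensions \cite{barbot95,fenley}.

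\framed{
\begin{thm}\label{thm main}
An Anosov flow with $\dim E_u=1$ on a closed connected $4$-manifold is orbit equivalent to a Cannon-Thurston flow if and only if it has no product strip. Otherwise, some stable plane contains uncountably many disjoint arcs which span product strips.
\end{thm}}

The hyperbolic metric, the lattice and the Peano curve are thus produced by the dynamics alone. In particular, the stable leaf space of a flow without product strips is a line. This fails in dimension three, where many flows without product regions have branching leaf spaces \cite{fenley}.

Ghys \cite{ghys84} proved that an Anosov flow on a three dimensional circle bundle is a geodesic flow, up to finite covers and orbit equivalence. Theorem \ref{thm main} gives the four dimensional counterpart.

\framed{
\begin{thm}\label{thm bundle}
Let $M$ be a closed connected $4$-manifold which is a circle bundle, or whose fundamental group has an infinite cyclic normal subgroup. Up to time reversal, every Anosov flow on $M$ is orbit equivalent to a Cannon-Thurston flow.
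\end{thm}}

We do \textbf{not} prove that a four dimensional Anosov flow with product strips is a suspension. By Theorem \ref{thm main}, this is the one statement still needed to know that suspensions and Cannon-Thurston flows are the only Anosov flows in dimension four.

\subsection{Earlier results on codimension one flows and on uniformization}

Verjovsky \cite{verjovsky} proved that codimension one Anosov flows are transitive in dimension at least four, and Barbot \cite{barbot95} studied their orbit spaces. Ghys \cite{ghys88} and Simi\'c \cite{simic} showed that volume preserving ones are suspensions when the foliations are regular enough. Invariant Peano curves are studied for their own sake by Calegari and Loukidou \cite{CL}.

A second group of results starts from a conformal structure. Ghys \cite{ghys95} treated holomorphic Anosov systems, and Sadovskaya \cite{sadovskaya}, Fang \cite{fang} and Zhang \cite{zhang} treated uniformly quasiconformal ones. We take from \cite{ghys95} the idea of comparing the Schwarzian derivatives of holonomies with areas. In our setting no conformal structure is given, and most of the work goes into constructing one.

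The principle that bounds on moduli yield a conformal structure is due to Cannon \cite{cannon} and Bonk-Kleiner \cite{bonk-kleiner}. Bourdon and Kleiner \cite{bourdon-kleiner} obtained such bounds for Coxeter groups by using that two planar path families of large modulus cannot cross. A modulus proof of Cannon's conjecture for all hyperbolic groups with sphere boundary was recently given in \cite{openai}. Our Theorem \ref{thm capacity} is an analogue of that result, and we do not use it. It does not apply here, because at the outset no group acts on a sphere. There are only partially defined holonomies, and $\pi_1(M)$ is not a hyperbolic group.

\subsection{Consequences for topology}

Let the flow have no product strip. Theorem \ref{thm main} gives the following.
\begin{itemize}
\item \textbf{Fundamental group.} There is an exact sequence $1\to\Z\to\pi_1(M)\to\Gamma\to1$, where $\Gamma$ is a cocompact lattice in $\Isom(\Hyp)$.
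\item \textbf{Topological type.} By Selberg's lemma, a finite cover of $M$ is homeomorphic to an oriented circle bundle over a closed hyperbolic $3$-manifold.
\item \textbf{Morse complex.} On that cover, the cohomology of the complex of \cite{meddane} is read from the Gysin sequence of this bundle.
\end{itemize}

\subsection{Outline of the proof}

Pulling back the metric by the flow at time $-n$ gives a conformal structure on each stable leaf. Let $\sigma_n$ be the largest capacity of a unit annulus in these structures.
\begin{itemize}
\item If $(\sigma_n)$ is bounded, the stable leaves are quasisymmetric to $\C$ and carry an invariant conformal structure. We show that holonomies are M\"obius maps. The flow is then a suspension or a Cannon-Thurston flow.
\item If $(\sigma_n)$ is unbounded, we average the extremal path families over $n$. The limit is a measured family of disjoint arcs whose images under holonomy never cross. Thanks to the averaging, one finite measure controls all their magnifications.
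\item If such an arc spans no product strip, one of its points escapes to infinity under unstable holonomy. Magnifying near that point expands the transverse measure by an arbitrarily large factor. The absence of strips in the opposite direction bounds the overlaps between the magnified families. This contradicts the finiteness of the measure.
\end{itemize}

\subsection{Organization of the article}
\begin{itemize}
\item Section \ref{sec prelim} fixes the notation for orbit spaces and holonomies.
\item Section \ref{sec capacity} states the two results on capacities and deduces Theorems \ref{thm main} and \ref{thm bundle}.
\item Sections \ref{sec conformal} and \ref{sec orbifold} treat bounded capacities.
\item Sections \ref{sec lamination} and \ref{sec counting} treat unbounded capacities. They do not depend on the previous two.
\end{itemize}

\section{Dynamical preliminaries.}\label{sec prelim}

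Throughout, $\varphi^t$ is a smooth Anosov flow on a closed connected $4$-manifold $M$, with $\dim E_u=1$. By structural stability, our theorems extend to $C^1$ vector fields. We work on the universal cover $\Mt$ and write $G=\pi_1(M)$. The strong stable and strong unstable leaves of $x\in\Mt$ are $W^s(x)\cong\R^2$ and $W^u(x)\cong\R$. The segment of radius $R$ around $x$ in $W^u(x)$ is $W^u_R(x)$. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{The orbit space}

\begin{prop}[Verjovsky \cite{verjovsky}, Barbot \cite{barbot95}]\label{prop orbit}
The flow is transitive, so that all weak stable and weak unstable leaves are dense in $M$. The orbit space $\Ocal$ of the lifted flow is homeomorphic to $\R^3$, and $\Mt\to\Ocal$ is a trivial $\R$-bundle. The leaves $W^s(x)$ and $W^u(x)$ project homeomorphically onto closed subsets $P_x$ and $\ell_x$ of $\Ocal$, called planes and lines, which form two transverse foliations. A plane separates $\Ocal$ and meets each line at most once.
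\end{prop}

We orient the lines coherently, and we denote by $G_0\subset G$ the subgroup, of index at most two, which preserves this orientation. The space $\Acal$ of planes is a simply connected $1$-manifold, possibly not Hausdorff, on which $G$ acts minimally. The planes met by a line form an open interval of $\Acal$. Since planes separate, two such intervals intersect along an interval, on which they induce the same order.

\subsection{Rescaled metrics}

For $x,y$ in the same strong stable leaf and $t\in\R$, let $d_t(x,y)$ be the distance between $\varphi^{-t}x$ and $\varphi^{-t}y$ in their strong stable leaf. This is the distance of a smooth Riemannian metric. We denote its balls by $B_t(x,r)$, and we write $B(x,r)=B_0(x,r)$. Diameters refer to $d_0$ unless stated otherwise.

We choose an adapted metric, and rescale it and the time, so that negative times contract the strong unstable leaves and
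\begin{equation}\label{eq scales}
10^s\,d_t\le d_{t+s}\le\Lambda^s d_t\qquad(s\ge0)
\end{equation}
for some $\Lambda$. We also arrange that the exponential maps of the strong stable leaves are $2$-bi-Lipschitz on balls of radius $100$. All the surfaces $(W^s(x),d_t)$ then have uniformly bounded geometry.

\subsection{Holonomies}

Let $W,W'$ be strong stable leaves and let $g\in G$. The \emph{holonomy} $h_g:W\to W'$ sends $x$ to the point of $W'$ whose orbit lies on the line $g\ell_x$, when there is such a point. It is a homeomorphism between open subsets of $W$ and $W'$. Inverses and compositions of holonomies are restrictions of holonomies. Note that $\varphi^t:W\to\varphi^tW$ is a holonomy.

\begin{definition}
The holonomy $h=h_g$ is \textbf{$(k,R)$-regular} at $x$ if
$$h(x)\in W^u_R(\varphi^{-\tau}gx)\quad\text{for some $\tau$ with }|\tau-k|\le R .$$
It is $(k,R)$-regular on a set if it is so at each point of that set.
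\end{definition}

Thus $k$ measures a magnification and $R$ a distortion. On any compact subset of its domain, a holonomy is $(0,R)$-regular for some $R$.

\begin{lemma}\label{lem regular}
For every $R\ge1$ there is $r_R>0$ such that the following holds whenever $h$ is $(k,R)$-regular at $x$.
\begin{enumerate}[label=(\alph*)]
\item The map $h$ is defined and $(k,R+1)$-regular on $B_k(x,r_R)$. As a map from $(B_k(x,r_R),d_k)$ to $(W',d_0)$, it has a modulus of continuity which depends only on $R$. So does its inverse.
\item For every $A$ there is $A'=A'(A,R)$ such that, when $n-k$ is large in terms of $A$ and $R$,
$$h\big(B_n(x,A)\big)\subset B_{n-k}(hx,A'),\qquad h^{-1}\big(B_{n-k}(hx,A)\big)\subset B_n(x,A').$$
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $W$ by $\varphi^{-k}gW$, we may assume $k=0$ and $g=1$. Then (a) follows from the local product structure and the compactness of $M$. For $n$ large, $B_n(x,A)$ lies in $B(x,r_R)$. Since negative times contract unstable leaves, $\varphi^{-n}h\varphi^n$ is $(0,R+1)$-regular on $\varphi^{-n}B(x,r_R)$. Cut a $d_n$-geodesic of length at most $A$ into pieces shorter than $r_{R+1}$ and apply (a) to each piece. This gives the first inclusion. The second is the same statement for $h^{-1}$.
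\end{proof}

The next lemma brings every stable disc into one of finitely many leaves.

\begin{lemma}[Model leaves]\label{lem model}
There are points $o_1,\dots,o_p\in\Mt$, with leaves $W_i=W^s(o_i)$, such that for every $x\in\Mt$ one can find $i$ and $g\in G_0$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The holonomy $h_g:W^s(x)\to W_i$ is $(0,1)$-regular on $B(x,10)$, changes distances in this ball by at most $1/100$, and sends $x$ into $B(o_i,1/100)$.
\item The plane $g^{-1}P_{o_i}$ meets the open positive ray of $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $x$, take $o\ne x$ very close to $x$ on the positive half of $W^u(x)$. Both properties hold with $g=1$ for all points of a neighborhood of $x$. We conclude by compactness of $\Mt/G_0$.
\end{proof}

\section{Capacities of stable annuli}\label{sec capacity}

Let $\Ccal$ be a family of paths in a strong stable leaf. We denote by $\Mod_n\Ccal$ its conformal modulus for the metric $d_n$. This is the infimum of $\int\varrho^2$ over the Borel functions $\varrho\ge0$ whose integral along each rectifiable path of $\Ccal$ is at least $1$. Let $\Ccal(x)$ be the family of paths which join $\overline B(x,1)$ to the complement of $B(x,2)$. For integers $n\ge0$ we set
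$$\boxed{\ \sigma_n=\sup_{x\in\Mt}\Mod_n\Ccal(x).\ }$$
By \eqref{eq scales}, $\sigma_n$ is finite and $C^{-1}\sigma_n\le\sigma_{n+1}\le C\sigma_n$. Applying the flow, we see that for integers $j\le n$,
\begin{equation}\label{eq ring}
\text{the paths crossing }\{1<d_j(x,\cdot)<2\}\text{ have }\Mod_n\le\sigma_{n-j}.
\end{equation}
For fixed $x$, these annuli are disjoint and nested.

\framed{
\begin{thm}\label{thm capacity}
If $(\sigma_n)$ is unbounded, some plane contains uncountably many disjoint arcs which span product strips.
\end{thm}
\begin{thm}\label{thm bounded}
If $(\sigma_n)$ is bounded, the flow is orbit equivalent to the suspension of a hyperbolic automorphism of $\mathbb T^3$ or to a Cannon-Thurston flow.
\end{thm}}

Unbounded capacities do occur, for instance in the suspension of a toral automorphism whose two stable eigenvalues have different moduli.

\begin{proof}[Proof of Theorem \ref{thm main}]
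In a suspension every line meets every plane. So Theorems \ref{thm capacity} and \ref{thm bounded} show that a flow which is not orbit equivalent to a Cannon-Thurston flow has uncountably many disjoint arcs as stated.

Conversely, suppose that the flow is orbit equivalent to a Cannon-Thurston flow. Lift $f$ to a periodic map $\R\to\Sn^2$. It is onto, because its image is closed and invariant. The space $\Ocal$ is the set of pairs $(a,\xi)\in\R\times\Sn^2$ with $\xi\ne f(a)$, where $\xi$ is the backward endpoint of the geodesic. Orbits with the same $a$ are forward asymptotic, so the planes are the slices on which $a$ is constant. Orbits on a line are backward asymptotic, so the lines are the components of the slices on which $\xi$ is constant. A ray issued from $(a,\xi)$ therefore stops at the first parameter $a'$ with $f(a')=\xi$. Distinct points of a plane give distinct values of $a'$, so there is no product strip.
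\end{proof}

\begin{proof}[Proof of Theorem \ref{thm bundle}]
Since $\Mt$ is contractible, the fibre of a circle bundle generates an infinite cyclic normal subgroup. So in both cases there is $\zeta\in G_0$ generating such a subgroup. The function $d(x,\zeta x)$ is $G$-invariant, hence bounded by some $D$. We show that there is no product strip.

A nontrivial element of $G$ which fixes a plane or a line fixes an orbit in it. The plane of this orbit is then an isolated fixed point in $\Acal$. The fixed set of $\zeta$ in $\Acal$ is $G$-invariant, so it is empty by minimality. In particular $\zeta$ fixes no line. By \cite{barbot98}, $\zeta$ has a canonical axis in $\Acal$. It is either an open line, or a bi-infinite chain of closed intervals in which consecutive endpoints are not separated. The axis is $G$-invariant. In the second case the endpoints would form an invariant set which is not dense. So the axis is open, and minimality gives $\Acal\cong\R$. We may assume that $\zeta$ translates in the positive direction.

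We use two standard facts on the weak stable leaves $\widetilde P\subset\Mt$. First, since $\Acal$ is Hausdorff and $M$ is compact, points of $\widetilde P$ at bounded distance in $\Mt$ are at bounded distance in $\widetilde P$. Second, by \eqref{eq scales}, $\widetilde P$ is quasi-isometric to a hyperbolic approximation of $P$ in the sense of \cite[Ch.~6]{BS}. It is Gromov hyperbolic, its orbits are quasigeodesics, and its ideal boundary consists of their common forward endpoint and of their pairwise distinct backward endpoints. Therefore:
\begin{equation}\label{eq same line}
\begin{gathered}
\text{two lines which meet a common plane, and whose backward}\\
\text{half-orbits are at finite Hausdorff distance in $\Mt$, are equal.}
\end{gathered}
\end{equation}
If a line $\ell$ met both $P$ and $\zeta P$, then \eqref{eq same line} would give $\zeta^{-1}\ell=\ell$, which is impossible.

Now suppose that an arc of $P$ spans a positive strip; the negative case is symmetric. Its rays meet exactly the planes of an interval $[P,P^*)$ with $P^*\le\zeta P$. Since planes separate, $\widetilde P$ and $\widetilde P^*$ are at Hausdorff distance at most $D$, and the nearest point map between them is a quasi-isometry. So for all points $x$ of the arc except at most one, the backward half-orbit of $x$ is at finite distance from that of some $x^*\in P^*$. The lines of $x$ and $x^*$ both meet the planes just before $P^*$. They are equal by \eqref{eq same line}. Thus the line of $x$ meets $P^*$, a contradiction.
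\end{proof}

\section{Invariant conformal structures}\label{sec conformal}

\textbf{In this section and the next one}, we assume that $(\sigma_n)$ is bounded. We use classical facts on quasiconformal maps from \cite{ahlfors,vaisala}.

\subsection{Uniformization of the stable leaves}

For distinct points $x,y$ of a strong stable leaf $W$, let $\lev(x,y)$ be the real number $t$ such that $d_t(x,y)=1$. A homeomorphism $F:W\to\C$ is \emph{$H$-round} if
\begin{equation}\label{eq round}
H^{-1}e^{-Ht}\le\frac{|F(x)-F(y)|}{|F(x)-F(y')|}\le He^{-t/H}
\quad\text{whenever }t=\lev(x,y)-\lev(x,y')\ge0 .
\end{equation}
Quasiconformal homeomorphisms of $\C$ are power quasisymmetric. So composing $F$ with one of them changes $H$ by an amount controlled by its dilatation.

\begin{lemma}
There is $H$ such that every strong stable leaf has an $H$-round chart.
\end{lemma}

\begin{proof}
By \eqref{eq ring}, the nested annuli around any point with $j\le n$ all have bounded capacity in $(W,d_n)$. This surface is therefore parabolic. Let $F_n:(W,d_n)\to\C$ be a conformal homeomorphism. Teichm\"uller's estimate for ring domains, together with the superadditivity of their moduli, gives $\theta<1$ such that
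\begin{equation}\label{eq teich}
|F_nx-F_ny|\le C\theta^l\,|F_nx-F_ny'|
\end{equation}
whenever $d_{j+l}(x,y)\le1$, $d_j(x,y')\ge2$ and $j\le j+l\le n$.

Let $j\le n-2$. Any two points of the connected set $\{y:j\le\lev(x,y)\le j+1\}$ are joined in it by a chain of boundedly many points $y_i$ with $d_{j+2}(y_i,y_{i+1})\le1$. Since $d_{j+2}(y_i,x)\ge2$, inequality \eqref{eq teich} centered at $y_i$ gives
$$|F_ny_{i+1}-F_nx|\le(1+C)\,|F_ny_i-F_nx|.$$
So $|F_n-F_nx|$ varies by a bounded factor on this set. With \eqref{eq teich}, this proves \eqref{eq round} for $F_n$, with a uniform $H$, as long as the levels are at most $n-2$.

Normalize $F_n$ at two fixed points. These estimates and the maximum principle make the sequence $(F_n)$ locally equicontinuous. Any limit satisfies \eqref{eq round}. It is injective and proper, hence a homeomorphism onto $\C$.
\end{proof}

\begin{prop}\label{prop conformal}
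Every plane $P$ has a coordinate $z_P:P\to\C$, defined up to affine maps, such that all holonomies are conformal or anticonformal in these coordinates. Those with $g=1$ are holomorphic. The coordinates are uniformly round on the strong stable leaves.
\end{prop}

\begin{proof}
Let $h$ be a holonomy defined at $x$. After conjugation by a large negative time, it is $(k,1)$-regular at this point for some $k$. By Lemma \ref{lem regular}(b),
$$\lev(hx,hy)=\lev(x,y)-k+O(1)$$
for $y$ close to $x$, with a universal constant. In round charts the linear dilatation of $h$ is therefore bounded at every point. So all holonomies are uniformly quasiconformal.

We now apply the argument of Sullivan \cite{sullivan} and Tukia \cite{tukia}. Choose countably many strong stable leaves which together meet every line. There are countably many holonomies between them. At almost every point, pull back the standard conformal structure by all those which are defined there. We get a bounded subset of the hyperbolic plane of conformal structures, and its circumcenter defines a bounded measurable invariant conformal structure. Holonomy extends it to all strong stable leaves. The measurable Riemann mapping theorem, applied in the round charts, gives the coordinates. We orient them by an orientation of $E_s$ on $\Mt$.
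\end{proof}

For $x\in\Mt$, let $z_x$ be the coordinate on $P_x$ normalized by
$$z_x(x)=0,\qquad \max_{\overline B(x,1)}|z_x|=1 .$$
It is unique up to a rotation, and we regard it as a function on the set of lines meeting $P_x$.

Modulo rotations, $z_x$ depends continuously on $x$. Indeed, if $x_i\to x$, the $z_{x_i}$ are normalized univalent functions on domains which exhaust $P_x$. Their limits are univalent on $P_x\cong\C$, hence affine, and they have the same normalization as $z_x$.

Define $a_t(x)>0$ by $|z_{\varphi^tx}|=a_t(x)\,|z_x|$. The balls $B_t(x,1)$ are strictly nested, so $a_t(x)$ decreases strictly in $t$. By roundness, it goes from $+\infty$ to $0$, uniformly in $x$, and
\begin{equation}\label{eq area}
\text{the area of }B_n(\varphi^nx,1)\text{ in the coordinate }z_{\varphi^nx}\text{ is comparable to }a_n(x)^2 .
\end{equation}
By continuity and compactness, $|dz_x|$ and $|dz_y|$ are comparable at the line $\ell_x$ when $x$ and $y$ are at bounded distance in a weak stable or weak unstable leaf. Hence $a_n(x)$ and $a_n(y)$ are comparable when this holds both at time $0$ and at time $n$.

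\subsection{Holonomies are M\"obius maps}

\begin{prop}\label{prop mobius}
In the coordinates $z_P$, holonomies along lines are locally M\"obius.
\end{prop}

\begin{proof}
Let $S(P,P')$ be the Schwarzian derivative of $z_{P'}$ with respect to $z_P$. It is a holomorphic quadratic differential on the set of lines meeting $P$ and $P'$. It depends continuously on the planes, and $S(P,P'')=S(P,P')+S(P',P'')$.

Let $y,y'\in W^u_L(x)$. By Lemma \ref{lem regular} and roundness, $z_y$ and $z_{y'}$ are univalent on a disc $|z_x|<2r$, where $r$ depends only on $L$. The Kraus-Nehari bound and Cauchy's estimate give
\begin{equation}\label{eq kraus}
S(P_y,P_{y'})=F(z_x)\,dz_x^2,\qquad |F|+|F'|\le C_L\ \text{ on }\{|z_x|<r\}.
\end{equation}
Define a continuous path $s_x:W^u(x)\to\C$ by letting $s_x(y)$ be the value of $S(P_x,P_y)/dz_x^2$ at $\ell_x$. For $y$ in a bounded segment of $W^u(x)$, the path $s_x$ is the image of $s_{\varphi^ny}\circ\varphi^n$ under a similarity whose ratio is comparable to $a_n(y)^2$.

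\textbf{Step 1: the paths $s_x$ are locally rectifiable.} By \eqref{eq kraus}, it is enough to prove that
\begin{equation}\label{eq sum}
\sum_i a_n(y_i)^2\le C
\end{equation}
when the $y_i$ lie in $W^u_2(x)$ and the $\varphi^ny_i$ are $1$-separated along their unstable leaf.

Apply Lemma \ref{lem model} at $\varphi^ny_i$. We get an element $g_i$ and a point $w_i$ of a model leaf, and we may assume that the model point $o$ is the same for all $i$. The point $\varphi^{-n}w_i$ is at bounded weak unstable distance from $g_iy_i$. By \eqref{eq area}, the ball $B_n(w_i,1)\subset B(o,2)$ has area comparable to $a_n(y_i)^2$.

If the balls of indices $i$ and $j$ meet, then $g_ix$ and $g_jx$ are at bounded distance. For given $i$, this leaves boundedly many choices for $g_j$. For given $g_j$, the point $\varphi^ny_j$ is at bounded unstable distance from the unique point of $W^u(\varphi^nx)$ lying over $g_j^{-1}P_o$. This leaves boundedly many $j$. So the balls have bounded overlap, and \eqref{eq sum} follows.

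\textbf{Step 2: each path $s_x$ is contained in a straight line.} Call \emph{excess} of a path its length minus the distance between its endpoints. If $s_x$ takes three values which are not collinear, there are $L$, $c$ and a bounded neighborhood $U$ of $x$ such that $s_{x'}$ has excess at least $c$ on $W^u_L(x')$ for all $x'\in U$. Let $D\subset U$ be a closed stable disc, and let $(w_i)$ be a maximal $1$-separated subset of $(D,d_n)$. By \eqref{eq area},
$$\sum_ia_n(\varphi^{-n}w_i)^2\ge c .$$

By the local product structure, there are finitely many points $x_q$, independent of $n$, with the following property. For each $i$ there are $g_i\in G$, an index $q$ and a point $y_i\in W^u_1(x_q)$ which is very close to $g_i\varphi^{-n}w_i$ in its weak stable leaf. We take it so close that $g_i^{-1}\varphi^ny_i\in U$. Then $s_{x_q}$ has excess at least $c\,a_n(\varphi^{-n}w_i)^2$ on the interval $I_i=\varphi^{-n}W^u_L(\varphi^ny_i)$.

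For fixed $q$ these intervals have bounded overlap. Indeed, if $I_i$ meets $I_j$, then $g_ix$ and $g_jx$ are at bounded distance. Moreover $g_j$ determines $y_j$, which lies over the plane $g_jP_x$, and this leaves boundedly many $w_j$.

So, for one of the rectifiable paths $s_{x_q}$, there are families of disjoint and arbitrarily short intervals of $W^u_2(x_q)$ whose total excess stays bounded below. This is impossible, since the lengths of inscribed polygons converge to the length of the path when the mesh tends to zero.

\textbf{Step 3: the Schwarzian derivatives vanish.} Fix $x$, let $I=W^u_1(x)$, and let $D$ be a small disc of lines around $\ell_x$. By Step 2, the quotient of two of the differentials $S(P_x,P_y)$, $y\in I$, is real on $D$ wherever it is defined. It is therefore constant. So
$$S(P_x,P_y)=u(y)\,q\quad\text{on }D,$$
where $q\not\equiv0$ is a holomorphic quadratic differential, $u$ is continuous and $u(x)=0$.

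Suppose that $q/dz_y^2$ is not constant on $D$. There are then two lines in $D$ at which the values of $q/dz_{y'}^2$ differ by at least $c$, for all $y'$ near $y$. Let $y',y''$ be near $y$, with $\varphi^ny''\in W^u_2(\varphi^ny')$. In the coordinate $z_{\varphi^ny'}$, the disc $D$ has diameter $O(a_n(y'))$. By \eqref{eq kraus}, the oscillation of $S(P_{y'},P_{y''})/dz_{y'}^2$ on $D$ is $O(a_n(y')^3)$. Hence
$$|u(y'')-u(y')|\le C a_n(y')^3 .$$
Summing over a subdivision, using \eqref{eq sum} and letting $n\to\infty$, we find that $u$ is constant near $y$.

Let $E\subset I$ be the set of points near which $u$ is not constant. For $y,y'\in E$, both $q/dz_y^2$ and $q/dz_{y'}^2$ are constant. So $z_{y'}$ is an affine function of $z_y$ on $D$, and $u(y)=u(y')$. The continuous function $u$ is constant on $E$ and locally constant elsewhere. It is therefore identically zero. Holonomy along a long segment is a composition of such maps, which ends the proof.
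\end{proof}

\section{Construction of the hyperbolic orbifold: proof of Theorem \ref{thm bounded}}\label{sec orbifold}

\subsection{The developing map}

By Proposition \ref{prop mobius}, the foliation of $\Ocal$ by lines has a $G$-invariant transverse M\"obius structure. Since $\Ocal$ is simply connected, there are a developing map $\dev:\Ocal\to\Sn^2$, constant on lines, and a homomorphism $\rho:G\to\Isom(\Hyp)$ for which it is equivariant. On $P_x$ we have $\dev=A_x\circ z_x$ for a M\"obius map $A_x$. Modulo rotations of $z_x$, this map depends continuously on $x$. We set
$$f(P_x)=A_x(\infty).$$
The map $f:\Acal\to\Sn^2$ is continuous and equivariant. Moreover, recording the plane and the developed image of an orbit gives a homeomorphism
$$\Ocal\longrightarrow\{(P,\xi)\in\Acal\times\Sn^2:\ \xi\ne f(P)\}.$$
If a sequence $P_i$ had two distinct limits $P$ and $P'$, then for $\xi\notin\{f(P),f(P')\}$ the sequence $(P_i,\xi)$ would have two limits in $\Ocal$. Hence $\Acal$ is Hausdorff, and $\Acal\cong\R$.

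Extend $A_x$ to the upper half-space $\C\times\R_+$, and define
$$\Theta:\Mt\longrightarrow\Acal\times\Hyp,\qquad \Theta(x)=\big(P_x,A_x(0,1)\big).$$
Then $\Theta(\varphi^tx)=(P_x,A_x(0,1/a_t(x)))$. So $\Theta$ maps the orbit of $x$ bijectively onto the geodesic from $\dev(x)$ to $f(P_x)$ in $\{P_x\}\times\Hyp$. It is a continuous equivariant bijection between $4$-manifolds, hence a homeomorphism. In particular, the diagonal action of $G$ on $\Acal\times\Hyp$ is free, proper and cocompact.

Suppose first that $f$ is constant, equal to $\infty$. The logarithm of the height in $\Hyp$ is a continuous function on $\Mt$, which $G$ changes by additive constants. It increases by a definite amount in unit time. Its class in $H^1(M;\R)$ is thus positive on all asymptotic cycles, and the flow has a global cross-section by Schwartzman's theorem \cite{schwartzman}. The return map is a codimension one Anosov diffeomorphism. By Franks and Newhouse \cite{franks,newhouse}, it is conjugate to an automorphism of $\mathbb T^3$.

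\textbf{From now on}, $f$ is not constant. Then $\rho(G)$ preserves no nonempty finite set $F\subset\Sn^2$. Indeed, $\dev^{-1}(F)$ would be a closed invariant proper union of lines. It would be empty by Proposition \ref{prop orbit}, and this forces $f$ to be constant.

\subsection{Discreteness}

The next lemma is a topological form of a theorem of Epstein \cite{epstein} on transversely hyperbolic flows. We give a direct proof by the commutator argument of Zassenhaus.

\begin{lemma}
The group $\Gamma=\rho(G)$ is discrete.
\end{lemma}

\begin{proof}
For a compact interval $J\subset\Acal$ and $p\in\Hyp$, let $|J|_p$ be the least number of intervals $J'$ covering $J$ such that $J'\times\{p\}$ has diameter at most $1$ in $\Mt$. This quantity is subadditive and $G$-invariant. By cocompactness, $|J|_{p'}\le C|J|_p$ when $d(p,p')\le1$. Fix a point $(P_0,p_0)$. Call $g\in G$ \emph{small} if $d(\rho(g)p_0,p_0)\le1$, and put $\|g\|=|[P_0,gP_0]|_{p_0}$. We have three estimates.
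\begin{enumerate}[label=(\roman*)]
\item At most $Cm$ small elements satisfy $\|g\|\le m$. Indeed, the corresponding points of the orbit of $(P_0,p_0)$ lie in $O(m)$ sets of bounded diameter.
\item If the products $g_1\cdots g_i$ are small for all $i\le r$, then $\|g_1\cdots g_r\|\le C\sum\|g_i\|$.
\item For fixed $s\in G$ and small $g$, we have $\|sgs^{-1}\|\le C_s\|g\|$.
\end{enumerate}
The last two follow from subadditivity, invariance and the comparison between base points.

By compactness, there is a finite set $\Sigma\subset G$ such that every subset of $\Sn^2$ with one or two points is moved by some element of $\rho(\Sigma)$. Suppose that $\Gamma$ is not discrete, and take $g_0$ with $\rho(g_0)\ne1$ very close to the identity. Given $g_i$, choose $s\in\Sigma$ which moves the fixed set of $\rho(g_i)$ in $\Sn^2$, and put
$$g_i'=sg_is^{-1},\qquad g_{i+1}=[g_i,g_i'].$$
Nontrivial commuting M\"obius maps close to the identity have the same fixed set, so $\rho(g_{i+1})\ne1$. Let $\eps_i$ be the distance from $\rho(g_i)$ to the identity. Then $\eps_{i+1}\le C\eps_i^2$ and $\|g_{i+1}\|\le C\|g_i\|$, so $\eps_i\|g_i\|\to0$.

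For $c$ small, the elements $g_i^a(g_i')^b$ with $0\le a,b\le c/\eps_i$ are small. They are pairwise distinct, because nonzero powers in this range are nontrivial and keep the same fixed sets. By (ii), they satisfy $\|\cdot\|\le C\|g_i\|/\eps_i$. So (i) gives $c^2\eps_i^{-2}\le C\|g_i\|/\eps_i$, a contradiction.
\end{proof}

The group $\Gamma$ is cocompact because $M$ is compact. The fibre of $M\to\Hyp/\Gamma$ over a point with trivial stabilizer is $\Acal/\ker\rho$, and it is compact. So $\ker\rho$ is infinite cyclic and this fibre is a circle. The group $\Gamma$ acts on it, and $f$ descends to a continuous equivariant map $\Sn^1\to\Sn^2$. Finally, $\Theta$ descends to an orbit equivalence with the corresponding Cannon-Thurston flow. This proves Theorem \ref{thm bounded}. \hfill$\square$

\section{Unbounded capacities and a measured family of arcs}\label{sec lamination}

\textbf{From now on}, we assume that $(\sigma_n)$ is unbounded. This section is devoted to the following statement.

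\begin{prop}\label{prop lamination}
There are a compact disc $Q$ in a strong stable leaf $W$, a Borel family $\Lcal$ of pairwise disjoint open arcs in $Q$, called \textbf{strands}, a nonatomic probability measure $m$ on $\Lcal$ and a finite measure $\mu$ on $Q$, with the following properties.
\begin{enumerate}[label={\bfseries(P\arabic*)}]
\item If a holonomy $h:W\to W$ sends a point $x$ of a strand $\lambda$ into a strand $\lambda'$, then it maps a neighborhood of $x$ in $\lambda$ onto a neighborhood of $h(x)$ in $\lambda'$.
\item For every compact subset $K$ of a strong stable leaf $W'$ and every $r>0$, there is a finite measure $\nu=\nu_{K,r}$ on $W'$ such that the following holds. Let $k\ge0$ be an integer, and let $h:W\to W'$ be $(k,R)$-regular on a measurable set $Y$. Let $S\subset\Lcal$ be measurable. Suppose that every strand of $S$ has a compact subarc in $Y$ whose image lies in $K$ and has diameter at least $r$. Then
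$$\boxed{\ m(S)^2\le C_R\,\mu(Y)\,\nu(hY),\ }$$
where $C_R$ depends only on $R$.
\end{enumerate}
\end{prop}

It will be essential that $\nu$ does not depend on $k$.

\subsection{Estimates at a finite level}

In each strong stable leaf, let $\Bcal_n$ be the cover by the unit $d_n$-balls centered at a maximal $1$-separated set. For each $A$, the dilated balls $AB$, $B\in\Bcal_n$, have bounded overlap.

In exponential coordinates at $x$, consider $[1,\frac75]\times[-\frac75,\frac75]$ and its images under the rotations of order four. We call these four sets the \emph{rectangles at $x$}. For such a rectangle $Q$, let $\Mod_nQ$ be the modulus of the paths joining its two long sides inside $Q$. These paths have diameter at least $1/5$, so $\Mod_nQ\le C\sigma_n$ by \eqref{eq ring} and a covering argument. Every path of $\Ccal(x)$ has a subpath of this kind. Hence
\begin{equation}\label{eq four}
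\Mod_n\Ccal(x)\le\sum_{Q\text{ at }x}\Mod_nQ .
\end{equation}

Fix a rectangle $Q$ and $n\ge2$, and put $\kappa=\Mod_nQ$. Map $(Q,d_n)$ conformally onto $[0,1/\kappa]\times[0,1]$, with the long sides going to the vertical ones. Let $\psi:Q\to[0,1]$ be the second coordinate, and let $\gamma_t$ be the path $\psi^{-1}(t)$. The measure $\mu=\kappa|\nabla\psi|^2\,d\mathrm{vol}$ is a probability measure on $Q$.

Let $\Ccal$ be a family of paths contained in a Borel set $Y$, and suppose that $\gamma_t$ has $I(t)$ nonoverlapping subpaths in $\Ccal$. For admissible $\varrho$, the coarea formula gives $\int I(t)\,dt\le\int_{Y\cap Q}\varrho\,|\nabla\psi|$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq length area}
\kappa\Big(\int_0^1I(t)\,dt\Big)^2\le\mu(Y)\,\Mod_n\Ccal .
\end{equation}
Let $\eta(Y)$ be the measure of the set of $t$ for which $\gamma_t$ meets $Y$. If $Y\subset Q$ is connected, this is the oscillation of $\psi$ on $Y$. From \eqref{eq ring} and \eqref{eq length area} we get
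\begin{equation}\label{eq eta}
\kappa\,\eta(B)^2\le\sigma_{n-l}\,\mu(3B)\qquad(B\in\Bcal_l,\ 2\le l\le n).
\end{equation}

\begin{lemma}\label{lem weights}
Let $K$ be a compact subset of a strong stable leaf, and let $r>0$. There are an integer $j$, finitely many points $x_i$ and, for $n\ge j+2$, measures $\omega_n$ supported in a fixed compact set, of mass $\sum_i\Mod_{n-j}\Ccal(x_i)$, such that
$$\sum_{B\in\Bcal_n,\ B\cap\gamma\ne\emptyset}\omega_n(10B)^{1/2}\ge c$$
for every path $\gamma$ in $K$ of diameter at least $r$. The constant $c$ is universal. The integer $j$ and the number of points depend only on $r$ and $\diam K$.
\end{lemma}

\begin{proof}
Choose $j\ge0$ with $10^jr\ge10$, cover $K$ by balls $B_j(y_i,1/2)$, and put $x_i=\varphi^{-j}y_i$. Let $v_i$ be equal to $0$ on $B_j(y_i,1)$, equal to $1$ outside $B_j(y_i,2)$, and $d_n$-harmonic in between. Its energy is $\Mod_{n-j}\Ccal(x_i)$. Let $\omega_n$ be the sum of the energy measures of the $v_i$.

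For some $i$, the path $\gamma$ meets $B_j(y_i,1/2)$ and leaves $B_j(y_i,3)$. So there is a chain of distinct balls of $\Bcal_n$, all meeting $\gamma$, along which the mean value of $v_i$ goes from $0$ to $1$. By the Poincar\'e inequality, the means on two consecutive balls $B,B'$ differ by at most $C\omega_n(10B)^{1/2}$.
\end{proof}

We put $\omega_n=0$ for $n<j+2$, and we write $Y^\eps$ for the $\eps$-neighborhood of $Y$.

\begin{lemma}\label{lem transfer}
Let $h$ be $(k,R)$-regular on a compact subset $Y$ of the leaf of $Q$. Let $K$, $r$ and $\omega_n$ be as above, in the target leaf. Let $T$ be the set of $t$ such that $\gamma_t$ has a subpath in $Y$ whose image lies in $K$ and has diameter at least $r$. For $n$ large in terms of $k,R,r,\eps$,
$$\kappa\,|T|^2\le C_R\,\mu(Y^\eps)\,\omega_{n-k}\big((hY)^\eps\big).$$
\end{lemma}

\begin{proof}
Integrating Lemma \ref{lem weights} over $T$ gives
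$$c\,|T|\le\sum_{B\in\Bcal_{n-k},\ B\cap hY\ne\emptyset}\omega_{n-k}(10B)^{1/2}\,\eta(Y\cap h^{-1}B).$$
By Lemma \ref{lem regular}(b), each set $Y\cap h^{-1}B$ meets boundedly many balls of $\Bcal_n$, and each ball of $\Bcal_n$ meets boundedly many of these sets. We conclude with the Cauchy-Schwarz inequality and \eqref{eq eta} for $l=n$.
\end{proof}

\subsection{Averaging over the levels}

Put $Z_N=\sum_{n=0}^N\sigma_n$.

\begin{lemma}\label{lem choice}
There are a rectangle $Q$ and a sequence of integers $N\to\infty$ along which
$$N/Z_N\longrightarrow0\qquad\text{and}\qquad Z_N':=\sum_{n=2}^N\Mod_nQ\ge cZ_N .$$
\end{lemma}

\begin{proof}
By \eqref{eq four}, for each $n$ there is a rectangle $Q_n$ with $\kappa=\Mod_nQ_n\ge\sigma_n/8$. Apply Lemma \ref{lem weights} at a level $l\le n$ to its paths $\gamma_t$, and integrate in $t$. With \eqref{eq eta}, we get
$$c\le\sum_{B\in\Bcal_l}\omega_l(10B)^{1/2}\eta(B)\le C\big(\sigma_l\,\sigma_{n-l}/\sigma_n\big)^{1/2}.$$
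Hence $\sigma_n\le C\sigma_l\sigma_{n-l}$. For the finitely many small values of $l$ not covered by this argument, the inequality follows from $\sigma_{n+1}\le C\sigma_n$. Therefore
$$Z_N\ge\sum_{l=0}^N\sqrt{\sigma_l\sigma_{N-l}}\ge cN\sqrt{\sigma_N}.$$
So $N/Z_N\to0$ along any sequence on which $\sigma_N\to\infty$.

Next, send $Q_n$ into a model leaf by Lemma \ref{lem model}. Apply Lemma \ref{lem transfer} with $Y=Q_n$, $K=\overline B(o_i,3)$ and $r=1/10$. For large $n$, we get $\sigma_n\le C\sum_l\Mod_{n-j}\Ccal(x_l)$, where $j$ and the finitely many points $x_l$ do not depend on $n$. By \eqref{eq four}, one of the rectangles at these points has the required property along a subsequence.
\end{proof}

We fix this rectangle $Q$, call $W$ its leaf, and write $\kappa_n,\psi_n,\gamma_{n,t},\mu_n$ for the objects attached to it. For each $N$ in the sequence, consider the following experiment:
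$$\boxed{\ \text{choose }n\in[2,N]\text{ with probability }\kappa_n/Z_N',\text{ and }t\in[0,1]\text{ uniformly.}\ }$$
Since $Z_N'\to\infty$, the index $n$ tends to infinity in probability.

\begin{lemma}
The laws of $(\psi_n,t,\gamma_{n,t})$ are tight. Here functions carry the uniform topology, and paths carry the uniform topology up to reparametrization.
\end{lemma}

\begin{proof}
Fix $r>0$. The paths in $Q$ of diameter at least $r$ have $\Mod_n\le C(r)\sigma_n$. By \eqref{eq length area}, the largest number of nonoverlapping subpaths of $\gamma_{n,t}$ of diameter at least $r$ has expectation at most
$$\frac{C(r)}{Z_N'}\sum_n\sqrt{\kappa_n\sigma_n}\le C'(r).$$
A family of paths in $Q$ for which this number is bounded for each $r$ is relatively compact \cite{AB}. So the paths are tight.

For $3\le J\le n$, a path $\gamma_{n,t}$ which meets $B_J(y,1)$ crosses the $J-1$ disjoint annuli \eqref{eq ring} with $2\le j\le J$. Averaging admissible functions for these annuli and using \eqref{eq length area}, we get
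$$\kappa_n\sup_y\eta\big(B_J(y,1)\big)^2\le(J-1)^{-2}\sum_{j=2}^J\sigma_{n-j}.$$
So the expectation of this supremum is at most $C/J+o(1)$ as $N\to\infty$. As $Q$ is uniformly locally connected, this controls the modulus of continuity of $\psi_n$ and gives tightness of the functions.
\end{proof}

We pass to a subsequence along which these laws converge, and along which the probability measures $\frac1{Z_N'}\sum_{n\le N}\kappa_n\mu_n$ converge to a measure $\mu$. Let $(\psi,t,\gamma)$ have the limit law. The variable $t$ is uniform and independent of $\psi$. By Skorokhod's theorem, we may assume that the convergence is almost sure.

\subsection{The strands}

\begin{lemma}\label{lem arc}
Almost surely, the image of $\gamma$ equals $\psi^{-1}(t)$, and it is a simple arc with both endpoints on $\partial Q$.
\end{lemma}

\begin{proof}
Clearly $\gamma$ lies in $\psi^{-1}(t)$. A function on $Q$ takes only countably many values at its local extrema, so almost surely $t$ is not one of them. Then $\psi-t$ takes both signs on every connected neighborhood of a point of $\psi^{-1}(t)$. The approximating level curves meet such a neighborhood, so the point lies on $\gamma$.

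The level set is thus a Peano continuum. By Moore's theorem \cite{moore}, a disjoint family of triods in the plane is countable. So almost surely the level set contains no triod, and it is an arc or a Jordan curve. If it were a Jordan curve, $\psi$ would take a value $s\ne t$ inside it. For $s'$ strictly between $s$ and $t$, the approximating curves $\gamma_{n,s'}$ would be trapped inside, whereas they reach $\partial Q$. Finally, an endpoint interior to $Q$ would have a small neighborhood which the arc does not disconnect. It would be a local extremum of $\psi$.
\end{proof}

\begin{lemma}\label{lem noncrossing}
Let $\psi'$ be a copy of $\psi$, independent of $(\psi,t,\gamma)$, and let $h:W\to W$ be a holonomy. Almost surely, $\psi'\circ h$ is constant on every subpath of $\gamma$ contained in $h^{-1}(\operatorname{int}Q)$.
\end{lemma}

\begin{proof}
Fix a compact set $Y\subset h^{-1}(\operatorname{int}Q)$, and run the experiment twice, with indices $n$ and $n'$. Let $X\le1$ be the largest oscillation of $\psi_{n'}\circ h$ on a subpath of $\gamma_{n,t}$ contained in $Y$. Put $l=\min(n,n')$, and let $\eta,\eta'$ be the set functions attached to the two indices. For large $l$, the variable $X$ is at most the sum of $\eta'(hB)$ over the balls $B\in\Bcal_l$ which meet $\gamma_{n,t}\cap Y$. By Lemma \ref{lem regular}(b) and \eqref{eq eta},
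$$\int_0^1X\,dt\le\sum_{B\cap Y\ne\emptyset}\eta(B)\,\eta'(hB)\le C\Big(\frac{\sigma_{|n-n'|}}{\kappa_n\kappa_{n'}}\Big)^{1/2}.$$
Averaging over $n$ and $n'$, and using $\kappa_n\le C\sigma_n$, we obtain
\begin{align*}
\mathbb E X&\le\frac{C}{Z_N^2}\sum_{l\le n\le N}\sqrt{\sigma_n\sigma_l\sigma_{n-l}}+o(1)\\
&\le\frac C{Z_N}\sum_{n\le N}\sqrt{\sigma_n}+o(1)\le C\sqrt{N/Z_N}+o(1).
\end{align*}
This tends to zero by Lemma \ref{lem choice}. Subpaths of $\gamma$ in the interior of $Y$ are limits of subpaths in $Y$. The result follows by exhausting $h^{-1}(\operatorname{int}Q)$ with compact sets.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop lamination}]
There are countably many holonomies from $W$ to itself, and the conclusion of Lemma \ref{lem noncrossing} is a closed condition on $\psi'$. So there is an event of full probability on which Lemma \ref{lem arc} holds, $0<t<1$, the function $\psi$ belongs to the support of its law, and Lemma \ref{lem noncrossing} holds for all $h$ and \emph{all} $\psi'$ in this support.

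On this event the arc $\psi^{-1}(t)$ joins the long sides of $Q$ and avoids the short ones. Its components in $\operatorname{int}Q$ are open arcs, closed in $\operatorname{int}Q$. Let $\lambda$ be the first one along which $\gamma$ passes from one long side to the other. Let $m$ be the law of $\lambda$, and let $\Lcal$ be a Borel set of full measure made of such arcs. The measure $m$ has no atom, since $\mathbb P(\psi(y)=t)=0$ for each $y\in Q$.

Let $\lambda\subset\psi^{-1}(t)$ and $\lambda'\subset\psi'^{-1}(t')$ be as in (P1). Then $\psi'\circ h$ is constant near $x$ on $\lambda$. So $h$ maps a neighborhood of $x$ in $\lambda$ into $\lambda'$. Since $h$ is injective and continuous, this proves (P1). Taking $h$ to be the identity shows that two strands are equal or disjoint.

We turn to (P2). Apply Lemma \ref{lem weights} to a compact neighborhood of $K$ and to $r/2$. The measures $\frac1{Z_N'}\sum_{n\le N}\omega_n$ have bounded mass. Let $\nu$ be a weak limit of them along a further subsequence.

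Let $U\supset Y$ be an open set on which $h$ is $(k,R+1)$-regular, and let $Y'\subset U$ be compact. Let $T_n$ be the set of Lemma \ref{lem transfer} for $Y'$ and these enlarged data. By that lemma and the Cauchy-Schwarz inequality,
$$\Big(\sum_{n\le N}\frac{\kappa_n}{Z_N'}|T_n|\Big)^2\le C_{R+1}\Big(\sum_{n\le N}\frac{\kappa_n}{Z_N'}\mu_n(Y'^\eps)\Big)\Big(\frac1{Z_N'}\sum_{n\le N}\omega_{n-k}\big((hY')^\eps\big)\Big)+o(1).$$
Since $k\ge0$, we have $\sum_{n\le N}\omega_{n-k}\le\sum_{n\le N}\omega_n$. For small $\eps$, the upper limit of the right-hand side is therefore at most $C_{R+1}\,\mu(U)\,\nu(hU)$.

Every compact subarc of $\lambda$ is the image of a subpath of $\gamma$. By Fatou's lemma, the same quantity bounds the square of the measure of the strands of $S$ which have a suitable subarc in the interior of $Y'$. Let $Y'$ exhaust $U$. Then let $U$ decrease to $Y$ by outer regularity. This gives (P2), after renaming the constant.
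\end{proof}

\section{Existence of product strips: proof of Theorem \ref{thm capacity}}\label{sec counting}

We prove that $m$-almost every strand contains an arc which spans a product strip. This implies Theorem \ref{thm capacity}, since $m$ has no atom. All the choices below are made measurably in the strand, by the measurable selection theorem. After removing null sets, the sets which occur are analytic, hence measurable.

\subsection{Short arcs}

Property (P2) improves when the subarcs are short.

\begin{lemma}\label{lem short}
After removing a null set from $\Lcal$, there are for each $\eps>0$ measurable sets $\Lcal(\eps,\delta)$, increasing to $\Lcal$ as $\delta\to0$, with the following property. Let $S\subset\Lcal(\eps,\delta)$, and for $\lambda\in S$ let $q_\lambda\subset\lambda$ be an arc of diameter at most $\delta$. Suppose that $h$ is $(k,R)$-regular on these arcs, for an integer $k\ge0$, and that each $h(q_\lambda)$ lies in $K$ and has diameter at least $3r$. Then
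$$m(S)\le C_R\,\eps\;\nu_{K,r}\Big(\bigcup_{\lambda\in S}h(q_\lambda)\Big).$$
\end{lemma}

\begin{proof}
Restrict $\mu$ to the union of the strands and project it to $\Lcal$. Remove an $m$-null set which carries the singular part of this projection. Disintegration gives finite measures $\mu_\lambda$ on the remaining strands such that $\mu=\int\mu_\lambda\,dm(\lambda)$ on their union.

Let $F_\lambda$ be the finite set of atoms of $\mu_\lambda$ of mass greater than $\eps/2$. Put $\lambda$ in $\Lcal(\eps,\delta)$ if every set of diameter at most $\delta$ contains at most one point of $F_\lambda$, and has $\mu_\lambda$-mass at most $\eps$ outside $F_\lambda$. For each $\lambda$ this holds when $\delta$ is small.

The set $q_\lambda\setminus F_\lambda$ contains a compact arc whose image has diameter at least $r$. Apply (P2) to $Y=\bigcup_{\lambda\in S}(q_\lambda\setminus F_\lambda)$, for which $\mu(Y)\le\eps\,m(S)$.
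\end{proof}

\subsection{The first escaping point}

This is where the absence of product strips is used, once in each direction.

\begin{lemma}\label{lem escape}
Let $\lambda$ be a strand in which no arc spans a product strip. There are a compact arc $\alpha\subset\lambda$ with an endpoint $e$, two points $b,b'\in\alpha\setminus\{e\}$ and $R\ge1$ such that:
\begin{enumerate}[label=(\roman*)]
\item every plane which meets the positive ray of $e$ meets the lines of all points of $\alpha$;
\item if a plane meets both $\ell_b$ and $\ell_{b'}$, and precedes on $\ell_b$ one of the planes in (i), then it contains the orbit of a point of $W^u_R(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any nondegenerate compact arc in $\lambda$. The positive ray of one of its points $x_0$ meets a plane which is missed by the line of another of its points. Let $(P_s)_{0\le s\le1}$ be the planes met by this ray, from $x_0$ up to that plane. The set of $s$ such that some line through the arc misses $P_s$ is closed, contains $1$ and does not contain $0$. Let $s^*$ be its minimum, and put $P^*=P_{s^*}$. The points whose lines miss $P^*$ form a closed set. So there is a subarc $\alpha$, from $x_0$ to a point $e$, such that $\ell_e$ misses $P^*$ and all the other lines through $\alpha$ meet $P^*$.

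The positive ray of $e$ meets exactly the planes $P_s$ with $s<s^*$. Otherwise its intersections with these planes would converge to a point $y$ as $s\to s^*$. By the product structure at $y$, the intersections of nearby lines with $P_s$ would converge to points of $P_y$. For lines through $\alpha\setminus\{e\}$ the limit lies in $P^*$. So $P_y=P^*$, which is absurd. This proves (i).

Now take a nondegenerate arc in $\alpha\setminus\{e\}$. It spans no negative strip. So it contains points $b,b'$ such that some plane $P^-$ meets the negative ray of $b$ and misses $\ell_{b'}$. The planes met by both $\ell_b$ and $\ell_{b'}$ form an interval. Hence a plane as in (ii) lies between $P^-$ and $P^*$ on $\ell_b$. This is a compact segment of $\ell_b$, which gives $R$.
\end{proof}

\subsection{End of the proof}

Suppose, for a contradiction, that Lemma \ref{lem escape} applies to a set $S$ of strands of positive measure. We write $\alpha_\lambda,e_\lambda,b_\lambda,b_\lambda'$ for the objects it provides, and $P$ for the plane of $W$.

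\medskip
\textbf{Step 1: uniform constants.} We shrink $S$ several times, keeping its measure positive. First, we may assume that $R$ is the same for all $\lambda\in S$. Choose a nondegenerate compact arc
$$q_\lambda\subset(\alpha_\lambda\setminus\{e_\lambda\})\cap B(b_\lambda,r_R)$$
which contains $b_\lambda$. We may assume that, for some $r_0>0$, each $q_\lambda$ has diameter at least $r_0$ and each set $q_\lambda\cup\{b_\lambda'\}$ is at distance at least $r_0$ from $e_\lambda$.

Put $\nu_0=\nu_{Q,r_0/3}$. Project its restriction to the union of the strands onto $\Lcal$, and discard the singular part and the set where the density is large. We may then assume that, for some $L$,
\begin{equation}\label{eq L}
\nu_0\Big(\bigcup_{\lambda\in S'}\lambda\Big)\le L\,m(S')\qquad\text{for all measurable }S'\subset S .
\end{equation}

\medskip
\textbf{Step 2: copies of $q_\lambda$ inside $Q$.} Let $\lambda\in S$ and $\beta\in G_0$. Consider the following situation:
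\begin{equation}\label{eq situation}
\begin{gathered}
\text{the plane $\beta P$ contains the orbit of a point $y\in W^u_R(b_\lambda)$,}\\
\text{and $h_\beta:W\to W$ maps an arc $q'\subset Q$ onto $q_\lambda$.}
\end{gathered}
\end{equation}
Let $x'=h_\beta^{-1}(b_\lambda)$. Then $y=\varphi^{-\tau}\beta x'$ for some $\tau\in\R$. The map $\varphi^{-\tau}\beta h_\beta^{-1}$ is the holonomy along lines from $W$ to $W^s(y)$, and it is $(0,R)$-regular at $b_\lambda$. Lemma \ref{lem regular}(a) applies on $q_\lambda$ and has two consequences:
\begin{itemize}
\item the $d_\tau$-diameter of $q'$ lies between two positive constants which depend only on $R$ and $r_0$;
\item $h_\beta$ is $(\lfloor\tau\rfloor,R')$-regular on $q'$, where $R'$ depends only on $R$.
\end{itemize}
Since $q'\subset Q$, the first point bounds $\tau$ from below.

Choose $\eps_0$ with $C_{R'}L\eps_0\le1/4$. Shrinking $S$ for the last time, we may assume that $S\subset\Lcal(\eps_0,\delta_0)$ for some $\delta_0$. There is $\tau_0\ge0$ such that $\tau>\tau_0$ implies $\diam q'\le\delta_0$. If $\tau\le\tau_0$, then $\beta$ sends a point of $Q$ into a fixed compact subset of $\Mt$. So there is a finite set $\Phi=\Phi^{-1}\subset G_0$, containing $1$, such that
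\begin{equation}\label{eq dichotomy}
\text{in situation \eqref{eq situation}, either }\beta\in\Phi,\ \text{ or }\tau\ge0\text{ and }\diam q'\le\delta_0 .
\end{equation}
The sets $S$ and $\Phi$ are now fixed.

\medskip
\textbf{Step 3: magnification at the escaping point.} Let $\eps>0$. Choose $\delta$ such that $m(S\cap\Lcal(\eps,\delta))\ge m(S)/2$, and then an integer $k\ge0$ with $10^{1-k}<\min(\delta,r_0)$.

For $\lambda\in S\cap\Lcal(\eps,\delta)$, apply Lemma \ref{lem model} at $\varphi^{-k}e_\lambda$. It gives a model leaf and an element $g(\lambda)\in G_0$. On a subset $S_1$ of measure at least $m(S)/2p$, the model leaf is the same, say $W_i$. Let $S_g$ be the set of $\lambda\in S_1$ with $g(\lambda)=g$.

Let $\lambda\in S_g$. The holonomy $h_g:W\to W_i$ is $(k,1)$-regular on $B_k(e_\lambda,10)$. The plane $g^{-1}P_{o_i}$ meets the positive ray of $e_\lambda$. By Lemma \ref{lem escape}(i), $h_g$ is therefore \emph{defined on the whole arc} $\alpha_\lambda$.

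Follow the arc $h_g(\alpha_\lambda)$ from $h_g(e_\lambda)$, which is close to $o_i$, until it first reaches $\partial B(o_i,2)$. Let $\pi(\lambda)$ be the open subarc between its last previous visit to $\partial B(o_i,1)$ and that point. We call it the \emph{crossing} of $\lambda$. The \emph{tail} $T(\lambda)$ is the part of $h_g(\alpha_\lambda)$ from the beginning of the crossing to the far end of the arc. Up to the end of the crossing, $\alpha_\lambda$ stays in $B_k(e_\lambda,5)$. So $h_g^{-1}\pi(\lambda)$ has diameter at most $\delta$, and the tail contains $h_g(q_\lambda)$ and $h_g(b_\lambda')$.

By (P1), applied to $h_g^{-1}h_{g'}$, two arcs $h_g(\alpha_\lambda)$ and $h_{g'}(\alpha_{\lambda'})$ which have a common point run together, in both directions, until one of them ends. It follows that
\begin{equation}\label{eq nested}
\begin{gathered}
\text{two crossings are disjoint or equal, and if they are equal,}\\
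\text{then one of the two tails contains the other.}
\end{gathered}
\end{equation}

Put $\nu_i=\nu_{\overline B(o_i,2),1/4}$. On the set of crossings, define $\bar\nu(X)=\nu_i(\bigcup X)$. This is a finite measure by \eqref{eq nested}. The map $\pi$ is injective on each $S_g$, since strands are disjoint. Let $m_g$ be the image of $m|_{S_g}$ under $\pi$. Lemma \ref{lem short} gives
\begin{equation}\label{eq density}
m_g=w_g\,\bar\nu,\qquad0\le w_g\le C_1\eps,
\end{equation}
where we take $w_g=0$ outside $\pi(S_g)$.

\medskip
\textbf{Step 4: comparison of the densities.} Let $g,g'\in G_0$ with $\beta=g^{-1}g'\notin\Phi$. Let $X$ be the set of crossings $\pi(\lambda)=\pi(\lambda')$ with $\lambda\in S_g$, $\lambda'\in S_{g'}$ and $T(\lambda)\subset T(\lambda')$. We claim that
\begin{equation}\label{eq quarter}
w_{g'}\le\tfrac14\,w_g\qquad\bar\nu\text{-almost everywhere on }X .
\end{equation}

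For such a pair, $h_\beta=h_g^{-1}h_{g'}$ maps a subarc $q'$ of $\alpha_{\lambda'}$ onto $q_\lambda$, and its image also contains $b_\lambda'$. So the plane $\beta P$ meets the lines of $b_\lambda$ and $b_\lambda'$. The plane $g'P$ precedes $P_{o_i}$, by the choice of $g'$. Hence $\beta P$ precedes $g^{-1}P_{o_i}$, which meets the positive ray of $e_\lambda$. By Lemma \ref{lem escape}(ii), we are in situation \eqref{eq situation}.

By \eqref{eq dichotomy}, $q'$ has diameter at most $\delta_0$, and $h_\beta$ is $(j,R')$-regular on $q'$ for an integer $j\ge0$. Let $X'\subset X$ be a measurable set on which $j$ is constant. Apply Lemma \ref{lem short} to the strands $\lambda'$ over $X'$ and to their subarcs $q'$. Using \eqref{eq L}, we get
$$m_{g'}(X')\le C_{R'}\,\eps_0\,\nu_0\Big(\bigcup_{\lambda\in S_g,\ \pi(\lambda)\in X'}q_\lambda\Big)\le C_{R'}\,\eps_0\,L\,m_g(X')\le\tfrac14\,m_g(X').$$
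This proves \eqref{eq quarter}.

\medskip
\textbf{Conclusion.} By \eqref{eq nested} and \eqref{eq quarter}, the following holds at $\bar\nu$-almost every crossing. If $w_g$ and $w_{g'}$ are positive and their ratio lies between $1/2$ and $2$, then $g^{-1}g'\in\Phi$. So each interval $(2^{-l-1}C_1\eps,\,2^{-l}C_1\eps]$ contains $w_g$ for at most $|\Phi|$ elements $g$. With \eqref{eq density}, this gives $\sum_gw_g\le2|\Phi|\,C_1\eps$. Integrating, we find
$$\frac{m(S)}{2p}\le m(S_1)=\int\sum_gw_g\,d\bar\nu\le2|\Phi|\,C_1\,\eps\,\max_{1\le i\le p}\nu_i(W_i).$$
The sets $S$ and $\Phi$ and the measures $\nu_i$ do not depend on $\eps$. Letting $\eps\to0$ gives a contradiction. This ends the proof of Theorem \ref{thm capacity}. \hfill$\square$

\end{document}
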